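\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\mathsf g}
\newcommand{\f}{\mathsf f}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Number variance of long-range Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G55, 82B05, 82B21}

\begin{abstract}
We prove that, at almost every temperature, the classical planar electron gas with interaction $1/|x|$ has number variance of exact order $R\log R$ in discs of radius $R$. More generally, at almost every temperature the Riesz gas with interaction $|x|^{-s}$ in dimension $d\ge2$ is hyperuniform if $0<s<(d+1)/2$ and has number variance of exact order $R^{d-1}$ if $s<d/2$. If $s\le1$, its smooth linear statistics have variance of the predicted order $R^s$.
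\end{abstract}
\maketitle

\section{Introduction}

We study density fluctuations of the thermodynamic limits of periodic Riesz gases. Fix $d\ge2$, $0<s<d$ and $\beta>0$, and put $a=d-s$. The kernel $\g(x)=|x|^{-s}$ has Fourier transform $\hat\g(k)=c_{d,s}|k|^{-a}$. On the torus $\T=(\R/L\Z)^d$ of volume $L^d=N$, consider the $N$-particle Gibbs measure
\begin{equation}\label{e.model}
\P_N\propto e^{-\beta H}dx_1\cdots dx_N,\qquad H=\sum_{i<j}\g_L(x_i-x_j),\qquad \g_L(x)=\frac1N\sum_{k\ne0}\hat\g(k)e^{ik\cdot x},
\end{equation}
where $k$ runs over $(2\pi/L)\Z^d$. Let $X$ be the periodic extension of $\sum_i\delta_{x_i}$ to $\R^d$, and let $\nu=X-dx$. The process $X$ is stationary with intensity one, so its laws are tight. An \emph{infinite volume Riesz gas} is any weak limit point as $N\to\infty$. For $d-1<s<d$ these are the circular Riesz gases of \cite{DV}.

A stationary point process is \emph{hyperuniform} if $\Var X(B_R)=o(R^d)$, where $B_R$ is the ball of radius $R$ about the origin \cite{Tor}. Riesz gases are expected to be hyperuniform, with structure factor of order $|k|^{d-s}$ near zero; see \cite{Lew} for background. Accordingly, smooth linear statistics at scale $R$ should have variance of order $R^s$. The number variance should be of order $R^{d-1}$, $R^{d-1}\log R$ or $R^s$, according as $s<d-1$, $s=d-1$ or $s>d-1$. The borderline case $d=2$, $s=1$ describes classical electrons confined to a plane, for which the long-wavelength behavior has been studied in physics since the 1970s \cite{Baus}. Our main result is the following.

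\begin{theorem}\label{t.main}
Let $d\ge2$ and $0<s<(d+1)/2$. For Lebesgue almost every $\beta>0$, every infinite volume Riesz gas is hyperuniform. More precisely, for $R\ge2$ and $\varphi\in C_c^\infty(\R^d)$,
\begin{equation}\label{e.main}
\Var X(B_R)\le C\begin{cases}R^{d-1}&\text{if }s<d/2,\\ R^{d-1}\log R&\text{if }s=d/2,\\ R^{2s-1}&\text{if }s>d/2,\end{cases}
\qquad \Var X(\varphi(\cdot/R))\le C_\varphi R^{\max(s,2s-1)}.
\end{equation}
If $s>d/2$, the set of $\beta$ at which some infinite volume gas is not hyperuniform has Hausdorff dimension at most $(2s-d)/(d+2-2s)$.
\end{theorem}

There is no high temperature assumption. By Theorem~\ref{t.lower} below, the first bound in \eqref{e.main} is sharp for $s<d/2$ and for the planar electron gas, and the second is sharp for $s\le1$. The theorem does not prove the whole prediction. It leaves out a null set of temperatures and the range $s\ge(d+1)/2$, and the exponent $2s-1$ is not expected to be sharp for $s>1$.

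In dimension one, Boursier \cite{Bou} obtained the sharp variances, using the convexity of the interaction. In higher dimensions, most earlier work concerns confined Coulomb gases. Lebl\'e \cite{Leb} proved hyperuniformity of the two-dimensional logarithmic gas at all temperatures, and Boursier and Lebl\'e \cite{BL} recently constructed a fluid phase for it. Serfaty \cite{Ser} bounded the variance of smooth statistics of the Coulomb gas by $R^{2d-4}$. Cohen and Hern\'andez \cite{CH} gave a short proof that the fluctuations on the torus have at most the corresponding size. Lachi\`eze-Rey \cite{LR} transferred Serfaty's bound to balls, obtaining for stationary limits the orders $R$ in $d=2$ and $R^2\log R$ in $d=3$.

For $d-2<s<d$, Peilen and Serfaty \cite{PS} proved local laws and fluctuation bounds for confined gases, as well as a central limit theorem when $s$ is small enough. The Riesz analogue of Serfaty's variance bound is $R^{2s}$. This is already of Poisson order at $s=d/2$, hence for the planar electron gas and for the four-dimensional Coulomb gas. Theorem~\ref{t.main} improves it by a factor $R^{\min(s,1)}$.

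The proof starts from the transport method of \cite{LS,BBNY,Ser}, which reduces the problem to the fluctuations of a stress tensor (the ``anisotropy'' of \cite{LS}). Those papers control the anisotropy by comparing free energies, and \cite{Ser} uses regularity of the free energy for this purpose. We make the comparison by copying. We condition a cube of the gas on an unusual value of a linear statistic, and tile a much larger torus with independent copies of it. If the stress in the cube were biased, then shearing the copies, or changing the temperature, in one of the two possible directions would produce a state with too little free energy. The copies are neither screened nor neutralized, and the total error is of surface order.

To state the result from which Theorem~\ref{t.main} follows, put
\[
Z_n=\frac1{n!}\int_{\T^n}e^{-\beta H},\qquad \f_N(\beta)=1-\frac1N\log Z_N,\qquad S_N(k)=\frac1N\E\Big|\sum_{j=1}^Ne^{ik\cdot x_j}\Big|^2 .
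\]
Unless stated otherwise, $\E$ and $\|\cdot\|_p$ refer to $\P_N$. The spectral measure $\sigma_N=N^{-1}\sum_{k\ne0}S_N(k)\delta_k$ satisfies $\E|\nu(f)|^2=\int|\hat f|^2d\sigma_N$.

\begin{proposition}\label{p.main}
The functions $\f_N$ converge on $(0,\infty)$ to a concave function $\f$. Let $0<\alpha\le1$, and suppose that $b=2\alpha/(1+\alpha)$ satisfies $b>2s-d$. Suppose also that, for some $e_*\in\R$ and all small $t$,
\begin{equation}\label{e.reg}
\f(\beta+t)\ge\f(\beta)+e_*t-C|t|^{1+\alpha}.
\end{equation}
Then, with $\gamma=\max(s,2s-b)$,
\begin{equation}\label{e.spec}
\limsup_{N\to\infty}\sigma_N(B_\kappa)\le C\kappa^{2d-\gamma}\qquad(0<\kappa\le1).
\end{equation}
\end{proposition}

We also need an a priori bound on the potential $h(x)=\sum_i\g_L(x-x_i)$. Let
\[
M(\ell,p)=\sup\Big\{\Big\|\int fh\Big\|_p:\ f\text{ deterministic},\ |f|\le\ell^{-d}\one_{B_\ell}\Big\}.
\]

\begin{proposition}\label{p.apriori}
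For every $\beta>0$ there is $C$ such that the following hold for all large $N$. We have $M(\ell,4)\le C$ for all $\ell\ge1$, and $M(\ell,\lfloor\ell^{s/2}\rfloor)\le C$ for $1\le\ell\le L$. Moreover $\E X(B_1)^4\le C$, and
\begin{equation}\label{e.spec0}
\sigma_N(B_\kappa)\le C\kappa^{2a}\quad(\kappa\le1),\qquad \sigma_N(B_\kappa)\le C\kappa^d\quad(\kappa\ge1).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Define
\begin{equation}\label{e.W}
W_N(r)=r^{2d}\int(1+r|k|)^{-d-1}\sigma_N(dk).
\end{equation}
The decay of Bessel functions gives $\E\nu(B_R)^2\le CW_N(R)$. If \eqref{e.spec} holds with some $\gamma\in(0,2d)$, a dyadic decomposition and \eqref{e.spec0} give
\begin{equation}\label{e.Wbound}
\limsup_{N\to\infty}W_N(r)\le Cr^{d-1}\sum_{1\le2^j\le r}2^{j(\gamma-d+1)}\qquad(r\ge1).
\end{equation}
In the same way, the rapid decay of $\hat\varphi$ gives $\limsup_N\E\nu(\varphi(\cdot/R))^2\le C_\varphi R^\gamma$. Because fourth moments are bounded, these variances converge along every weakly convergent subsequence.

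Let $m=-\f''$, a Radon measure. Condition \eqref{e.reg} holds at every $\beta$ for which $m([\beta-t,\beta+t])/t^\alpha$ stays bounded as $t\downarrow0$. The remaining $\beta$ form a set of zero $\alpha$-dimensional Hausdorff measure \cite[Theorem 6.9]{Mat}. Taking $\alpha=b=1$ proves \eqref{e.main}. If $\alpha>(2s-d)/(d+2-2s)$, then $b>2s-d$ and $\gamma<d$, which gives the last assertion.
\end{proof}

The predicted orders are lower bounds without any restriction on $s$ or $\beta$. This is an application of the classical inequality of Mermin \cite{Mer}.

\begin{theorem}\label{t.lower}
Let $d\ge2$, $0<s<d$ and $\beta>0$. For every infinite volume Riesz gas, every nonzero $\varphi\in C_c^\infty(\R^d)$ and all large $R$,
\[
\Var X(B_R)\ge c\begin{cases}R^{d-1}&\text{if }s<d-1,\\ R^{d-1}\log R&\text{if }s=d-1,\\ R^{s}&\text{if }s>d-1,\end{cases}
\qquad \Var X(\varphi(\cdot/R))\ge c_\varphi R^s ,
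\]
with $c,c_\varphi>0$.
\end{theorem}

In particular, at almost every temperature a planar Riesz gas has number variance $O(R)$ if and only if $s<1$, and for $s=1$ the variance is of exact order $R\log R$.

Throughout, constants may depend on $d$, $s$, $\beta$ and the data in \eqref{e.reg}, but not on $N$, on the length scales, or on the order $p$ of a moment.

\section{Proof of Proposition~\ref{p.main}}

We first express the energy and the stress as stationary fields. We then describe the argument informally and carry it out. Proposition~\ref{p.apriori} is proved in Section~\ref{s.apriori}, using only the material of Section~\ref{s.defs}.

\subsection{Definitions and elementary bounds}\label{s.defs}
We decompose $\g$ in the manner of Fefferman and de la Llave \cite{FL}. Fix a smooth radial function $\psi$ which is positive on $B_1$ and zero elsewhere. Put $\psi_{z,r}(x)=\psi((x-z)/r)$ and $\mu(dr)=r^{-d-s-1}dr$. By scaling, $\psi$ can be normalized so that
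\[
\g(x-y)=\int_0^\infty\!\!\int_{\R^d}\psi_{z,r}(x)\psi_{z,r}(y)\,dz\,\mu(dr).
\]
The kernel $\g_L$ is obtained by periodizing the contribution of each $r$ and subtracting its mean. By scaling, $|\g_L-\g|\le CL^{-s}$ on $[-L/2,L/2]^d$.

Let $\g_0$ and $\g_1$ be the contributions of $r\le1$ and $r>1$ to $\g$. The function $\g_0$ is nonnegative, vanishes outside $B_2$, and is at least $c|x|^{-s}$ on $B_{1/2}$. Hence every configuration $Y$ of $n$ points satisfies
\begin{equation}\label{e.pairs}
\sum_{x\ne y,\ |x-y|\le4}|x-y|^{-s}+\sum_{I}Y(I)^2\le C\Big(n+\sum_{x\ne y}\g_0(x-y)\Big),
\end{equation}
where $I$ runs over a partition into cubes of side between $1$ and $2$.

If $\xi$ is a configuration $Y$ minus a bounded density, put
\[
q_r^\xi(f,f')=\xi(f)\xi(f')-\one_{\{r\le1\}}Y(ff'),\qquad q_r=q_r^\nu .
\]
For a configuration $Y$ of $n$ points on $\T$ and $\rho=n/N$, expanding the square gives
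\begin{equation}\label{e.H}
2H(Y)=\int_0^\infty\!\!\int_\T q_r^{Y-\rho}(\psi_{z,r},\psi_{z,r})\,dz\,\mu(dr)-n\big(\g_1(0)+m_0L^{-s}\big),
\end{equation}
where $m_0L^{-s}=\lim_{x\to0}(\g_L-\g)(x)$. Therefore
\begin{equation}\label{e.stab}
|2H-\cE|\le Cn(1+\rho),\qquad \cE=\sum_{i\ne j}\g_0(x_i-x_j)+\int_1^\infty\!\!\int_\T\big((Y-\rho)(\psi_{z,r})\big)^2dz\,\mu(dr)\ge0,
\end{equation}
with distances taken in $\T$.

Since $\g_L$ has mean zero, Jensen's inequality gives $Z_N\ge N^N/N!$. Together with \eqref{e.stab}, this shows that $\f_N$ is bounded, locally uniformly in $\beta$, and that $\E e^{\beta H/2}\le e^{CN}$. Thus
\begin{equation}\label{e.energy}
\|\cE\|_p\le CN\qquad(1\le p\le N).
\end{equation}
If $r\le1$ and $|f|,|f'|\le\one_{B(z,r)}$, then $|q_r(f,f')|\le D_{z,r}$, where $D_{z,r}=n(n-1)+2n|B_r|+|B_r|^2$ with $n=X(B(z,r))$. By stationarity, \eqref{e.pairs} and \eqref{e.energy},
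\begin{equation}\label{e.small}
\int_0^1\E D_{z,r}\,\mu(dr)\le C,\qquad \E X(B_r)^2\le Cr^d\quad(r\le1).
\end{equation}

\begin{lemma}\label{l.Z}
If $n\le N$, then $Z_n\le Z_N$. If $n\ge N$, then $\log(Z_n/Z_N)\le C(n-N)+C(n-N)^2/N$. The constant is locally uniform in $\beta$.
\end{lemma}

\begin{proof}
Jensen's inequality in the last variable gives $(n+1)Z_{n+1}\ge NZ_n$. For the other direction, let $\E_n$ be the $n$-particle Gibbs expectation on $\T$, and let $h_i=\sum_{j\ne i}\g_L(x_i-x_j)$. By Jensen's inequality, exchangeability and \eqref{e.stab},
\[
\frac{NZ_{n-1}}{nZ_n}=\E_ne^{\beta h_n}\ge\exp\Big(\frac{2\beta}n\E_nH\Big)\ge e^{-C(1+n/N)}.
\]
Multiplying these inequalities over $n$ proves the lemma.
\end{proof}

To treat many test functions at once, define for a signed measure $\xi$
\[
[\xi]_{z,r}=\sup\{|\xi(f)|:\ f\in C_c^\infty(B(z,r)),\ |\nabla^jf|\le r^{-j}\text{ for }0\le j\le4d\}.
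\]
Fix a smooth cutoff $\vartheta$ equal to one on $B_1$ and supported in $B_2$, and let $\vartheta_n(x)=\vartheta(x)e^{in\cdot x}$. Expanding $f$ in a Fourier series gives
\begin{equation}\label{e.series}
[\xi]_{z,r}\le C\sum_{n\in\Z^d}(1+|n|)^{-4d}\,\big|\xi\big(\vartheta_n((\cdot-z)/r)\big)\big| .
\end{equation}
By Minkowski's inequality and stationarity,
\begin{equation}\label{e.tails}
\Big\|\int fh\Big\|_p\le CM(\ell,p)\qquad\text{whenever }|f(x)|\le\ell^{-d}(1+|x-z|/\ell)^{-d-a}.
\end{equation}
We have $\nu(f)=c_{d,s}^{-1}\int h\,(-\Delta)^{a/2}f$ and $|(-\Delta)^{a/2}\vartheta_n(x)|\le C(1+|n|)^{2d+1}(1+|x|)^{-d-a}$. We also have $|\hat\vartheta_n(k)|^2\le C(1+|n|)^{d+1}(1+|k|)^{-d-1}$. So \eqref{e.series} yields
\begin{equation}\label{e.semi}
\big\|[\nu]_{z,r}\big\|_p\le Cr^sM(r,p),\qquad \E[\nu]_{z,r}^2\le CW_N(r).
\end{equation}
Note that $W_N(r)$ and $W_N(2r)$ are comparable.

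The \emph{energy density}, and the \emph{stress} associated with a matrix $A$, are the stationary fields
\begin{align*}
e(z)&=\frac12\int_0^\infty q_r(\psi_{z,r},\psi_{z,r})\,\mu(dr)-\frac12\g_1(0),\\
\tau_A(z)&=\int_0^\infty\Big(\frac{\tr A}2q_r(\psi_{z,r},\psi_{z,r})+q_r\big(\psi_{z,r},A(\cdot-z)\cdot\nabla\psi_{z,r}\big)\Big)\mu(dr).
\end{align*}
By \eqref{e.H}, $\E e(0)=\E H/N+O(L^{-s})$. Since $(x-z)\cdot\nabla\psi_{z,r}=-r\partial_r\psi_{z,r}$, integration by parts on $(0,1)$ and on $(1,\infty)$ gives, for almost every $z$,
\begin{equation}\label{e.trace}
\tau_{\mathrm{Id}}(z)=-s\,e(z)+\tfrac12\nu(\psi_{z,1}^2)+\text{const}.
\end{equation}
All errors at scale $\ell\ge1$ will be measured by
\begin{equation}\label{e.eps}
\ep_N(\ell)=\frac1\ell+\int_1^\infty\min(r/\ell,1)\,W_N(r)\,\mu(dr)+\ell^{-d}W_N(\ell)^{1/2}.
\end{equation}

\subsection{Plan of the proof}
This subsection is only a guide. We pretend that $\alpha=1$ and $\ep_N(\ell)\approx1/\ell$.
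\begin{itemize}
\item Let $u$ be a mean-zero weighted average of $h$ at scale $\ell$. It is a smooth linear statistic divided by $\ell^s$, so we want $\E u^2\lesssim\ell^{-s}+\ell^{-1}$.
\item Integration by parts gives $\E u^2\lesssim\ell^{-s}+\ell^{-1}+|\E u\bar\tau|$, where $\bar\tau$ is an average of the centered stress at scale $\ell$ (Lemma~\ref{l.ward}).
\item Let $t$ be any small random variable. For each value of $t$, tile a large torus with independent copies of a cube conditioned on that value. This costs $O(1/\ell)$ in free energy per unit volume (Lemma~\ref{l.copy}).
\item Test the new state at inverse temperature $\beta+t$, or after a shear of size $t$. As the same can be done with $-t$, we find $|\E t\bar\tau|\lesssim\E t^2+1/\ell$ (Proposition~\ref{p.stress}).
\item Take $t$ to be a small multiple of a truncation of $u$. Proposition~\ref{p.apriori} shows that the truncation is harmless.
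\end{itemize}
In fact $\ep_N(\ell)$ depends on the fluctuations being estimated, so the argument is repeated finitely many times.

\subsection{The rigorous argument}
By \eqref{e.spec0}, we have $W_N(r)\le C(r^{d-1}+r^{2s})\log(2r)$ for $r\ge1$, uniformly in large $N$. This function is $\mu$-integrable on $(1,\infty)$. With \eqref{e.small} and \eqref{e.semi}, it follows that
\begin{equation}\label{e.L1}
\E|e(0)|+\E|\tau_A(0)|\le C\quad(\|A\|\le1),\qquad \lim_{\ell\to\infty}\limsup_{N\to\infty}\ep_N(\ell)=0 .
\end{equation}

Consider a cube $Q=\lambda O[-\frac12,\frac12]^d$, where $\lambda\ge1$, $O$ is a rotation, and $L$ is large compared with $\lambda$. Let $\nu_Q=\one_Q\nu$. For a matrix $\Phi$ of determinant one, put
\[
\cH_Q(\Phi)=\frac12\iint_{x\ne y}\g(\Phi(x-y))\,\nu_Q(dx)\nu_Q(dy).
\]
Given a traceless matrix $A$ with $\|A\|\le1$, we write $\cH_Q=\cH_Q(\mathrm{Id})$ and $\cH_Q'=\partial_t|_{t=0}\cH_Q(e^{tA})$. The cost of cutting out $Q$ is described by
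\[
\Xi_Q=\lambda^{d-1}+|\nu(Q)|+\lambda^{-s}[\nu_Q]_{0,d\lambda}^2+\int_1^\lambda\!\!\int_{\dist(z,\partial Q)\le2r}[\nu_Q]_{z,2r}^2\,dz\,\mu(dr).
\]
In a crystal, a flat face can carry a large charge. We therefore average over $Q$. Let $\E_\ell$ denote expectation when $X$ has law $\P_N$, $\lambda$ is uniform on $[\ell,2\ell]$ and $O$ is a uniform rotation, all independent.

\begin{lemma}\label{l.cut}
For $\ell\ge1$ and large $N$,
\[
\E_\ell\,\Xi_Q+\E_\ell\Big|\cH_Q-\int_Qe\Big|+\E_\ell\Big|\cH_Q'-\int_Q\tau_A\Big|\le C\ell^d\ep_N(\ell).
\]
\end{lemma}

\begin{proof}
Suppose that $f$ is bounded by one, is supported in a ball of radius $Cr$, and has total variation at most $Vr^{d-1}$, with $V\ge1$. Then $\int|f(\cdot+y)-f|^2\le2Vr^{d-1}|y|$. Averaging over $|y|\le1/\kappa$ and using Plancherel's theorem gives $\int_{|k|\ge\kappa}|\hat f|^2\le CVr^{d-1}/\kappa$. Consequently the average of $|\hat f(\frac\lambda\ell O^Tk)|^2$ over $\lambda$ and $O$ is at most $CVr^{2d}(1+r|k|)^{-d-1}$, and
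\begin{equation}\label{e.BV}
\E_\ell\big|\nu\big(f(\tfrac\ell\lambda O^{-1}\cdot)\big)\big|^2\le CV\,W_N(r).
\end{equation}

In $\Xi_Q$, substitute $z=\frac\lambda\ell Oz'$ and $r=\frac\lambda\ell r'$, and use \eqref{e.series} in the frame $O$. The resulting test functions have the form in \eqref{e.BV}, with $f=\one_{[-\ell/2,\ell/2]^d}\,\vartheta_n((\cdot-z')/2r')$ and $V=C(1+|n|)$. So each $[\nu_Q]^2_{z,2r}$ has mean at most $CW_N(r')$, while $z'$ ranges over a set of volume at most $Cr'\ell^{d-1}$. Likewise $[\nu_Q]^2_{0,d\lambda}$ and $\nu(Q)^2$ have mean at most $CW_N(\ell)$. This proves the bound on $\Xi_Q$.

The decomposition of $\g$ gives
\begin{align*}
\cH_Q&=\frac12\int_0^\infty\!\!\int_{\R^d}q_r^{\nu_Q}(\psi_{z,r},\psi_{z,r})\,dz\,\mu(dr)-\frac12\g_1(0)X(Q),\\
\cH_Q'&=\int_0^\infty\!\!\int_{\R^d}q_r^{\nu_Q}\big(\psi_{z,r},A(\cdot-z)\cdot\nabla\psi_{z,r}\big)\,dz\,\mu(dr).
\end{align*}
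Replacing $X(Q)$ by $\lambda^d$ costs $C|\nu(Q)|$. On these test functions, $q_r^{\nu_Q}=\one_Q(z)q_r$ unless $\dist(z,\partial Q)\le r$. For $r\le1$, the difference contributes at most $C\lambda^{d-1}$ in expectation, by \eqref{e.small}. For $r>1$, the remaining terms with $\nu_Q$ are at most $C\Xi_Q$; when $r>\lambda$ we use that each factor is at most $C[\nu_Q]_{0,d\lambda}$ and vanishes unless $|z|\le Cr$. The remaining terms with $\nu$ have mean at most $C\lambda^d\int_1^\infty\min(r/\lambda,1)W_N(r)\mu(dr)$, by \eqref{e.semi}.
\end{proof}

The second-order cost of a shear can be absorbed by raising the temperature slightly.

\begin{lemma}\label{l.shear}
There are $C_1,t_0>0$ such that, for $|t|\le t_0$ and every configuration,
\[
(\beta-C_1t^2)\,\cH_Q(e^{tA})\le\beta\cH_Q+\beta t\,\cH_Q'+Ct^2\big(X(Q)+\lambda^d\big).
\]
\end{lemma}

\begin{proof}
Put $n_Q=X(Q)+\lambda^d$ and
\[
\cH^+=n_Q+\frac12\sum_{x\ne y\in X\cap Q}\g_0(x-y)+\frac1{2(2\pi)^d}\int\hat\g_1|\hat\nu_Q|^2 .
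\]
Then $|\cH_Q-\cH^+|\le Cn_Q$. We claim that $|\partial_t^j\cH_Q(e^{tA})|\le C_2\cH^+$ for $j=1,2$ and $|t|\le1/2$.

For the part coming from $\g_0$, use $|\partial_t^j\g_0(e^{tA}x)|\le C|x|^{-s}\one_{\{|x|\le4\}}$ and \eqref{e.pairs}. For $\g_1$, the diagonal does not depend on $t$, so we may work in Fourier variables. The function $\hat\g_1(k)=\int_1^\infty r^{a-1}\hat\psi(rk)^2dr$ is at least $c|k|^{-a}$ on $B_{1/2}$. The same formula therefore gives
\[
|\partial_t^j\hat\g_1(e^{-tA^T}k)|\le C|k|^{-a}(1+|k|^2)^{-d}\le C\hat\g_1(k)+C(1+|k|^2)^{-d}.
\]
The last multiplier has a bounded, exponentially decaying kernel. Its quadratic form is thus at most $C\sum_I|\nu_Q|(I)^2\le C\cH^+$, again by \eqref{e.pairs}. This proves the claim.

For small $t$ it follows that $\cH_Q(e^{tA})\le\cH_Q+t\cH_Q'+C_2t^2\cH^+$ and $\cH_Q(e^{tA})\ge\frac12\cH^+-Cn_Q$. Take $C_1=2\beta C_2$.
\end{proof}

We now build the competing state. Write $\Ent$ for relative entropy with respect to the unit intensity Poisson process on the same region. Thus $N\f_N(\beta)=\Ent(\P_N)+\beta\E H$. Let $\bar\f=\limsup_N\f_N$.

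\begin{lemma}\label{l.copy}
Fix $N$ and $Q$, and let $E$ be an event with $\P_N(E)>0$. Let $\P^E_Q$ be the law of $X|_Q$ given $E$. If $\beta/2\le\beta'\le2\beta$, $\det\Phi=1$ and $\|\Phi\|,\|\Phi^{-1}\|\le2$, then
\[
\lambda^d\,\bar\f(\beta')\le\Ent(\P^E_Q)+\E\big[\beta'\cH_Q(\Phi)+C\,\Xi_Q\,\big|\,E\big],
\]
where $C$ does not depend on $E$.
\end{lemma}

\begin{proof}
Consider a second torus, of side $L'$ and integer volume $N'\to\infty$. Let $B=(\lambda+8)\Phi O$. Rounding the entries of $L'B^{-1}$ to integers gives matrices $B'\to B$ such that the lattice $\Gamma=B'\Z^d$ contains $L'\Z^d$. The sets $\Phi Q+y$, $y\in\Gamma/L'\Z^d$, will be called cells. Their number is $J=(1+o(1))N'/(\lambda+8)^d$, and their mutual distances exceed $2$.

Put into each cell the image under $\Phi$ of an independent sample of $\P^E_Q$. Fill the rest of the torus with an independent unit Poisson process. Call the resulting configuration $X'$, its number of points $n$, and its law $\P'$. Then $\Ent(\P')=J\Ent(\P_Q^E)$.

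\emph{Lower bound.} Apply the Gibbs variational principle for each value of $n$. With the partition functions of the new torus at inverse temperature $\beta'$, this gives
\[
\Ent(\P')+\beta'\E'H\ge N'-\E'\log Z_n+\sum_j\P'(n=j)\log\P'(n=j).
\]
The last sum is $O(\log N')$, since $\E'n=O(N')$. The variable $n-N'$ is a sum of $J$ copies of $\nu(Q)$ and a centered Poisson variable. Also $|\nu(Q)|+\lambda^{-d}\nu(Q)^2\le C\Xi_Q$. Lemma~\ref{l.Z} therefore gives
\begin{equation}\label{e.lowerF}
\Ent(\P')+\beta'\E'H\ge N'\f_{N'}(\beta')-CJ\,\E[\Xi_Q|E]-o(N').
\end{equation}

\emph{Energy.} Because $\g_{L'}$ has mean zero, $H(X')$ equals the off-diagonal energy of $X'-dx$. The Poisson part contributes nothing in expectation. The self-energy of each cell has mean $\E[\cH_Q(\Phi)|E]+o(1)$. Let $m$ be the image under $\Phi$ of the signed measure $\E[\nu_Q|E]$, and let $m_y$ be its translate by $y$. By independence, the interaction between cells has mean
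\[
\frac12\sum_{y\ne y'}\iint\g_{L'}\,dm_y\,dm_{y'} .
\]
We bound this from above, one scale $r$ at a time.

For $r\le\lambda$, the subtracted mean of the kernel gives a nonpositive contribution, since all the $m_y$ have the same mass. We discard it. For $r\le1$ nothing remains, because the cells are separated. For $1<r\le\lambda$, a ball $B(z,r)$ meets boundedly many cells, and it contributes only if it meets at least two. Hence these scales contribute at most
\[
CJ\int_1^\lambda\!\!\int_{\dist(z,\partial(\Phi Q))\le r}m(\psi_{z,r})^2\,dz\,\mu(dr)\le CJ\,\E[\Xi_Q|E].
\]
Here we used Jensen's inequality and $|\nu_Q(\psi_{z,r}\circ\Phi)|\le C[\nu_Q]_{\Phi^{-1}z,2r}$.

For $r>\lambda$, the kernel is positive definite, so we may add the terms $y=y'$. The measure $\sum_ym_y$ is $\Gamma$-periodic. With $\Gamma^*$ the reciprocal lattice, these scales contribute at most
\[
CJ\lambda^{-d}\int_\lambda^\infty\sum_{k\in\Gamma^*\setminus0}r^{2d}\hat\psi(rk)^2|\hat m(k)|^2\,\mu(dr).
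\]
For these $k$ we have $|k|\ge c/\lambda$ and $|\hat m(k)|^2\le C(\lambda|k|)^{8d}\,\E\big[[\nu_Q]^2_{0,d\lambda}\big|E\big]$. By the rapid decay of $\hat\psi$, the last display is at most $CJ\lambda^{-s}\E\big[[\nu_Q]^2_{0,d\lambda}\big|E\big]$.

Altogether, $\E'H\le J\,\E[\cH_Q(\Phi)+C\Xi_Q|E]+o(N')$. Insert this into \eqref{e.lowerF}, divide by $J$, and let $N'\to\infty$. As $\bar\f$ is bounded, replacing $(\lambda+8)^d$ by $\lambda^d$ costs only $C\lambda^{d-1}$.
\end{proof}

Let $\chi_\ell$ be the average of $\lambda^{-d}\one_Q$ over $\lambda\in[\ell,2\ell]$ and $O$. It is an even probability density supported in $B_{d\ell}$. The next estimate is the main step.

\begin{proposition}\label{p.stress}
The limit $\f=\lim_N\f_N$ exists. Assume \eqref{e.reg}, and let $\tau$ be either $e-e_*$ or $\tau_A$, with $A$ traceless and $\|A\|\le1$. For $\ell\ge1$, $N\ge N_0(\ell)$, $z\in\R^d$ and every function $F$ of $X$ with $|F|\le1$,
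\begin{equation}\label{e.stress}
\big|\E\big[F\,(\chi_\ell*\tau)(z)\big]\big|\le C\|F\|_2\,\ep_N(\ell)^{b/2}+C\ep_N(\ell).
\end{equation}
\end{proposition}

\begin{proof}
Write $\ep=\ep_N(\ell)$, and let $\P_Q$ be the law of $X|_Q$. The torus contains at least $(1-C\ell/L)N/\lambda^d$ disjoint translates of $Q$. Relative entropy with respect to a product measure is superadditive. Hence, by stationarity,
\begin{equation}\label{e.ent}
\lambda^{-d}\Ent(\P_Q)\le\f_N(\beta)-\beta\E e(0)+o(1),
\end{equation}
where $o(1)\to0$ as $N\to\infty$ at fixed $\ell$. Apply Lemma~\ref{l.copy} with no conditioning, $\beta'=\beta$ and $\Phi=\mathrm{Id}$, and average over $Q$. Lemma~\ref{l.cut} gives $\bar\f(\beta)\le\f_N(\beta)+C\ep+o(1)$. By \eqref{e.L1}, the limit $\f$ exists. It is concave because each $\f_N$ is. From now on $N$ is so large that $|\f_N(\beta)-\f(\beta)|$ and the $o(1)$ in \eqref{e.ent} are at most $1/\ell$.

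By stationarity we may take $z=0$. Decrease $t_0$ so that $t_0\le1/2$, $t_0\le\beta/2$, $C_1t_0^2\le\beta/2$, and \eqref{e.reg} holds on $[-t_0,t_0]$. Let $t=t(X)$ take values in $\ell^{-1}\Z\cap[-t_0,t_0]$. There are at most $3\ell$ such values. Conditioning on $t$ raises the mean relative entropy by the mutual information of $t$ and $X|_Q$, so
\[
\sum_{t'}\P_N(t=t')\Ent\big(\P_Q^{\{t=t'\}}\big)\le\Ent(\P_Q)+\log(3\ell).
\]
Since $d\ge2$, the last term is at most $C\ell^{d-1}$. Apply Lemma~\ref{l.copy} to each event $\{t=t'\}$, with $\beta'$ and $\Phi$ depending on $t'$. Sum with weights $\P_N(t=t')$, use \eqref{e.ent}, and average over $Q$. This gives
\begin{equation}\label{e.compare}
\E\f(\beta')\le\f(\beta)-\beta\E e(0)+\E_\ell\big[\lambda^{-d}\beta'\cH_Q(\Phi)\big]+C\ep .
\end{equation}

First take $\beta'=\beta+t$ and $\Phi=\mathrm{Id}$. By Lemma~\ref{l.cut}, the right side of \eqref{e.compare} is at most $\f(\beta)+\E[t\,(\chi_\ell*e)(0)]+C\ep$. By \eqref{e.reg}, the left side is at least $\f(\beta)+e_*\E t-C\E|t|^{1+\alpha}$.

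Next take $\beta'=\beta-C_1t^2$ and $\Phi=e^{tA}$. Note that $t^2X(Q)\le t^2\lambda^d+|\nu(Q)|$. By Lemmas~\ref{l.shear} and~\ref{l.cut}, the right side of \eqref{e.compare} is at most $\f(\beta)+\beta\E[t\,(\chi_\ell*\tau_A)(0)]+C\E t^2+C\ep$. The left side is at least $\f(\beta)-C\E t^2$, because $\f$ is locally Lipschitz.

In both cases we may replace $t$ by $-t$. Hence
\begin{equation}\label{e.twosided}
\big|\E\big[t\,(\chi_\ell*\tau)(0)\big]\big|\le C\E|t|^{1+\alpha}+C\ep .
\end{equation}
This extends to every $t(X)$ with $|t|\le t_0$: by \eqref{e.L1}, rounding $t$ towards zero changes the left side by at most $C/\ell$. Finally, take $t=\delta F$ with $\delta=\min(t_0,\ep^{1/(1+\alpha)}/\|F\|_2)$, and divide by $\delta$. As $\E|F|^{1+\alpha}\le\|F\|_2^{1+\alpha}$, we obtain \eqref{e.stress}.
\end{proof}

It remains to relate the stress to the density. For $\ell\ge1$, put
\[
v(x)=\ell^{1-d}(\nabla\psi)(x/\ell),\qquad u=-\int h\,\dv v .
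\]
Since $\hat\psi\ge c$ on $B_1$,
\begin{equation}\label{e.annulus}
\E u^2=\int\hat\g(k)^2|\ell k|^4\hat\psi(\ell k)^2\,\sigma_N(dk)\ge c\,\ell^{2a}\sigma_N\big(B_{1/\ell}\setminus B_{1/(2\ell)}\big).
\end{equation}

\begin{lemma}\label{l.ward}
If $G:\R\to[-1,1]$ is $1$-Lipschitz and $N\ge N_0(\ell)$, then
\[
\Big|\E\Big[G(u)\Big(u+\int\tau_{Dv(z)}(z)\,dz\Big)\Big]\Big|\le C\ell^{-s}+C\ep_N(\ell).
\]
\end{lemma}

\begin{proof}
Regard $v$ as a vector field on $\T$, and let $\partial_v=\sum_iv(x_i)\cdot\nabla_i$. The density $e^{-\beta H}$ is smooth and vanishes to infinite order at collisions. Integration by parts gives
\[
\beta\,\E[G(u)\,\partial_vH]=\E[G'(u)\,\partial_vu]+\E[G(u)\,\nu(\dv v)].
\]
Since $|\g_L*\nabla\dv v|\le C\ell^{-s-1}$ and $\int|v|\le C\ell$, the first term on the right is $O(\ell^{-s})$. By \eqref{e.semi}, the second is $O(\ell^{-d}W_N(\ell)^{1/2})$. So it is enough to show that $\partial_vH-u-\int\tau_{Dv(z)}(z)\,dz$ has $L^1$ norm at most $C\ep_N(\ell)$.

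Differentiate \eqref{e.H}, and write $X(v\cdot\nabla\psi_{z,r})=\nu(v\cdot\nabla\psi_{z,r})-\int\psi_{z,r}\dv v$. Since $h=\iint\nu(\psi_{z,r})\psi_{z,r}\,dz\,\mu(dr)$, we get
\[
\partial_vH=u+\int_0^\infty T_r\,\mu(dr),\qquad T_r=\int_{\R^d}q_r(\psi_{z,r},v\cdot\nabla\psi_{z,r})\,dz .
\]

For $r>\ell$, we have $|\nu(v\cdot\nabla\psi_{z,r})|\le C\ell^{1-d}r^{-1}[\nu]_{0,\ell}$, and this term vanishes unless $|z|\le2r$. Also $\|\nu(\psi_{z,r})\|_2\le Cr^s$, by Proposition~\ref{p.apriori} and \eqref{e.semi}. Thus
\[
\int_\ell^\infty\E|T_r|\,\mu(dr)\le C\ell^{1-d}W_N(\ell)^{1/2}\int_\ell^\infty r^{-2}dr\le C\ep_N(\ell).
\]
The scales $r>\ell$ in $\int\tau_{Dv(z)}(z)\,dz$ have $L^1$ norm at most $C\int_\ell^\infty W_N\,d\mu\le C\ep_N(\ell)$.

For $r\le\ell$, write $v(x)=v(z)+Dv(z)(x-z)+\mathcal R_z(x)$. Integration by parts in $z$ gives
\[
\int q_r(\psi_{z,r},v(z)\cdot\nabla\psi_{z,r})\,dz=\frac12\int\dv v(z)\,q_r(\psi_{z,r},\psi_{z,r})\,dz .
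\]
So the first two terms of the expansion give exactly the scale $r$ part of $\int\tau_{Dv(z)}(z)\,dz$. The remainder satisfies $|\nabla^j(\mathcal R_z\cdot\nabla\psi_{z,r})|\le C\ell^{-d-1}r^{1-j}$ for $j\le4d$, and vanishes unless $|z|\le2\ell$. By \eqref{e.small} and \eqref{e.semi}, its contribution has $L^1$ norm at most $C/\ell+C\int_1^\ell(r/\ell)W_N(r)\mu(dr)\le C\ep_N(\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
The convergence of $\f_N$ was shown in Proposition~\ref{p.stress}. Call $\theta\in[0,\min(s,b)]$ \emph{admissible} if \eqref{e.spec} holds with $\gamma=2s-\theta$. By \eqref{e.spec0}, $\theta=0$ is admissible. We must show that $\min(s,b)$ is admissible.

Let $\theta$ be admissible, and choose $0<\eta\le1$ with $\eta<a+\theta/2$. By \eqref{e.Wbound}, $\limsup_NW_N(r)\le C(r^{d-1}+r^{2s-\theta})\log(2r)$. Insert this into \eqref{e.eps}, using Fatou's lemma with the uniform bound on $W_N$, and the inequality $\min(r/\ell,1)\le(r/\ell)^\eta$. We obtain
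\begin{equation}\label{e.eta}
\ep_N(\ell)\le C\ell^{-\eta}\qquad(\ell\ge1,\ N\ge N_0(\ell)).
\end{equation}

We next pass from $\chi_\ell$ to smooth weights. Suppose $\|\zeta\|_{L^1}+\ell^2\|\nabla^2\zeta\|_{L^1}\le C$. Put $\ell_j=4^{-j}\ell$, $\zeta_0=\zeta$ and $\zeta_{j+1}=\zeta_j-\chi_{\ell_j}*\zeta_j$. Then $\|\nabla^2\zeta_j\|_{L^1}\le C2^j\ell^{-2}$. Since $\chi_{\ell_j}$ is even, Taylor's formula gives $\|\zeta_j\|_{L^1}\le C8^{-j}$. If $j_*$ is the first index with $\ell_{j_*}<1$, then
\[
\zeta=\sum_{j<j_*}\chi_{\ell_j}*\zeta_j+\zeta_{j_*}.
\]
Apply \eqref{e.stress} and \eqref{e.eta} to each term of the sum, and \eqref{e.L1} to the last term. As $\ell_j^{-\eta}\le4^j\ell^{-\eta}$, we find, for $\tau$ and $F$ as in Proposition~\ref{p.stress} and $N\ge N_0(\ell)$,
\begin{equation}\label{e.smoothstress}
\Big|\E\Big[F\int\zeta\tau\Big]\Big|\le C\|F\|_2\,\ell^{-\eta b/2}+C\ell^{-\eta}.
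\end{equation}

Expand $Dv$ in a basis consisting of the identity and traceless matrices. Each coefficient is a weight $\zeta$ as above. For the identity component use \eqref{e.trace}. Constants drop out because $\int\dv v=0$, and $\E|\nu(\psi^2*\dv v)|\le C\ep_N(\ell)$ by \eqref{e.semi}. Therefore \eqref{e.smoothstress} also holds with $\int\tau_{Dv(z)}(z)\,dz$ in place of $\int\zeta\tau$.

By Proposition~\ref{p.apriori}, there is a constant $K\ge1$ with $\|u\|_p\le K/2$ for $p=\lfloor\ell^{s/2}\rfloor$. Let $F=G(u)$ be $u/K$ truncated to $[-1,1]$. Then $Fu\ge F^2$. Lemma~\ref{l.ward} and \eqref{e.smoothstress} give
\[
\|F\|_2^2\le C\ell^{-s}+C\ell^{-\eta}+C\|F\|_2\,\ell^{-\eta b/2}.
\]
So $\|F\|_2^2\le C\ell^{-\theta'}$, where $\theta'=\min(s,\eta b)$. When $p\ge2$, we have $\E[u^2\one_{\{|u|>K\}}]\le K^22^{-p}$, while for bounded $\ell$ we simply use $\E u^2\le C$. Hence $\E u^2\le C\ell^{-\theta'}$ for $N\ge N_0(\ell)$. Now sum \eqref{e.annulus} over dyadic annuli, using \eqref{e.spec0} to interchange the sum and the upper limit. This shows that $\theta'$ is admissible.

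Finally, let $2\delta=a+b/2-1$. Since $b>2s-d$ and $d\ge2$, we have $\delta>0$. For $\theta\le b$, we have $a+\theta/2-\theta/b\ge2\delta$. So we may take $\eta=\min(1,\theta/b+\delta)$, which gives $\theta'=\min(s,b,\theta+b\delta)$. Starting from zero, we reach $\min(s,b)$ in finitely many steps.
\end{proof}

\section{Proof of Proposition~\ref{p.apriori}}\label{s.apriori}

We bound averages of $h$ from below by inserting particles, and from above by deleting them. Estimating the cost of such moves by Jensen's inequality, while accounting for the labels of the particles, is a technique of Thoma \cite{T1,T2}. Cohen and Hern\'andez \cite{CH} deduce fluctuation bounds from bounds on the Coulomb potential. The induction from large to small scales follows the pattern of \cite{AS}.

Let $\phi(x)=c\,\ell^{-d}(1+|x|^2/\ell^2)^{-(d+a)/2}$, normalized to have integral one. Then $|\nabla^j\phi|\le C_j\ell^{-j}\phi$. When a function is evaluated at a particle $x_i\in\T$, we use its periodization. In the next two lemmas, $\ell_0\le\ell\le L$ for a large constant $\ell_0$, and $p$ is an integer with $1\le p\le\ell^{s/2}$. The periodization of $\phi$ is then at most $C\ell^{-d}$.

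\begin{lemma}\label{l.insert}
If $0\le f\le4\phi$ and $\int f=1$, then $\|(\int fh)_-\|_p\le C+C\|X(\phi)\|_p$.
\end{lemma}

\begin{proof}
Let $Y$ consist of $p$ independent points with density $f$. By exchangeability,
\[
\E\,\E_Y\frac{e^{-\beta(H(X+Y)-H(X))}}{(1+X(f))^p}
=\frac{Z_{N+p}}{Z_N}\,\E_{N+p}\sum_{i_1,\dots,i_p}\frac{\prod_jf(x_{i_j})}{\big(1+X(f)-\sum_jf(x_{i_j})\big)^p},
\]
where the indices are distinct. Since $\sum_jf(x_{i_j})\le Cp\ell^{-d}\le1$, the sum on the right is at most one. By Lemma~\ref{l.Z}, the right side is at most $e^{Cp}$.

The mean of $H(X+Y)-H(X)$ over $Y$ is at most $p\int fh+Cp^2\ell^{-s}$. By Jensen's inequality, the variable $V=e^{-\beta\int fh}/(1+X(f))$ therefore satisfies $\|V\|_p\le C$. To conclude, note that $-\beta\int fh=\log V+\log(1+X(f))\le V+X(f)$.
\end{proof}

For deletion we use a second decomposition of $\g$. Let $w_r$ be the kernel of $(1-r^2\Delta)^{-4d}$, a continuous positive probability density. By scaling, $\g=c'\int_0^\infty r^{a-1}w_r\,dr$. Put
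\[
U_\rho=c'\int_\rho^\infty r^{a-1}\,w_r*\nu\,dr=\omega_\rho*h,\qquad \omega_\rho=\rho^{-d}\omega(\cdot/\rho),\qquad \hat\omega(k)=c''\int_{|k|}^\infty\frac{t^{a-1}dt}{(1+t^2)^{4d}}.
\]
Near zero, $1-\hat\omega$ is $|k|^a$ times a smooth function. At infinity, $\hat\omega$ is a symbol of order $a-8d$. Hence $\int\omega=1$, and
\begin{equation}\label{e.omega}
|\nabla^j\omega(x)|\le C(1+|x|)^{-d-a}\qquad(0\le j\le5d).
\end{equation}
Let $\tilde\phi=\omega*\phi$. Splitting the integral $\int\omega(y)(\phi(x-y)-\phi(x))\,dy$ at $|y|=(\ell+|x|)/2$ shows that $\tilde\phi/\phi\to1$ uniformly as $\ell\to\infty$. We may thus assume that $\phi/2\le\tilde\phi\le3\phi/2$.

\begin{lemma}\label{l.delete}
We have $\|(\int\tilde\phi h)_+\|_p\le C+C\|X(\phi)\|_p+C\ell^{-a}M(\ell,2p)^2$.
\end{lemma}

\begin{proof}
Write $\phi_i=\phi(x_i)$, and recall that $h_i=\sum_{j\ne i}\g_L(x_i-x_j)$. Given $X$, delete each particle $x_i$ independently with probability $p\phi_i\le1$. The probability that the deleted set is $Y$ is at most $\prod_{x_i\in Y}p\phi_i$. By Lemma~\ref{l.Z},
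\[
\E\sum_{Y\subset X}\Big(\prod_{x_i\in Y}p\phi_i\Big)e^{\beta(H(X)-H(X\setminus Y))}=\sum_{j=0}^N\frac{p^j}{j!}\frac{Z_{N-j}}{Z_N}\le e^p .
\]
Jensen's inequality over the deleted set gives $\E e^{\beta pV}\le e^p$, where
\[
V=\sum_i\phi_ih_i-p\sum_{i<j}\phi_i\phi_j\g_L(x_i-x_j).
\]
Since $y\le e^{y-1}$, it follows that $\|V_+\|_p\le1/\beta$. We now bound $V$ from below.

Let $n_i=\sum_{j\ne i}|x_i-x_j|^{-s}\one_{\{|x_i-x_j|\le1\}}$. In the decomposition of $h_i$ by the kernels $w_r$, the scales $r\le1$ contribute at least $cn_i-C$. The scales $r>1$ contribute $U_1(x_i)$ minus the self-interaction, which is at most $C\int_1^\infty r^{a-1-d}dr$. Thus
\begin{equation}\label{e.hi}
h_i\ge cn_i+U_1(x_i)-C .
\end{equation}

Partition $\T$ into equal cubes $I$ with diameter between $1/2$ and $1$, and let $\phi_I$ be the value of $\phi$ at the center of $I$. We have $\sum_{I'}\phi_{I'}(1+\dist(I,I'))^{-s}\le C\ell^{-s}$ and $2X(I)X(I')\le X(I)^2+X(I')^2$. Treating separately the pairs at distance at most one, we get
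\[
\sum_{i<j}\phi_i\phi_j\g_L(x_i-x_j)\le C\ell^{-d}\sum_i\phi_in_i+C\ell^{-s}\sum_I\phi_IX(I)^2\le C\ell^{-s}\sum_i\phi_i(n_i+1).
\]
As $p\ell^{-s}$ is small, \eqref{e.hi} now gives $V\ge X(\phi U_1)-CX(\phi)$.

The function $y_r=w_r*\nu$ solves $(1-r^2\Delta)^{4d}y_r=\nu$. Integration by parts, the Leibniz rule and the Cauchy--Schwarz inequality give, for $r\le\ell$,
\[
\nu(\phi y_r)=\sum_{j=0}^{4d}\binom{4d}jr^{2j}\int\nabla^j(\phi y_r)\cdot\nabla^jy_r\ge\Big(1-\frac{Cr}\ell\Big)\sum_{j=0}^{4d}\binom{4d}jr^{2j}\int\phi|\nabla^jy_r|^2 .
\]
This is nonnegative for $r\le\rho:=c\ell$, and we may assume $\rho\ge1$. So $\nu(\phi U_1)\ge\nu(\phi U_\rho)$. Since $\int\phi U_1=\int\tilde\phi h$, we conclude that
\[
\int\tilde\phi h\le V+CX(\phi)+|\nu(\phi U_\rho)| .
\]

By \eqref{e.omega} and \eqref{e.tails}, $\|\ell^j\nabla^jU_\rho(x)\|_{2p}\le CM(\ell,2p)$ for $j\le5d$. By the Sobolev embedding $W^{5d,1}\subset C^{4d}$, the same bound holds for $U^*_z=\max_{j\le4d}\sup_{B(z,\ell)}\ell^j|\nabla^jU_\rho|$. A smooth partition of unity, with centers $z$ on a grid of spacing comparable to $\ell$, gives
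\[
|\nu(\phi U_\rho)|\le C\sum_z\phi(z)\,[\nu]_{z,\ell}\,U_z^*,\qquad \sum_z\phi(z)\le C\ell^{-d}.
\]
H\"older's inequality and \eqref{e.semi} yield $\|\nu(\phi U_\rho)\|_p\le C\ell^{-a}M(\ell,2p)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.apriori}]
Let $|f|\le\ell^{-d}\one_{B_\ell}$, and fix $c>0$ with $c\,\ell^{-d}\one_{B_\ell}\le\phi/4$. Write
\[
c\int fh=\int\tilde\phi h-\int(\tilde\phi-cf)h .
\]
Lemma~\ref{l.delete} applies to the first term. After normalization, Lemma~\ref{l.insert} applies to the second. The same is true for $-f$. Also, the partition of unity used above gives $\|X(\phi)\|_p\le1+C\ell^{-a}M(\ell,p)$. Together these bounds show that
\begin{equation}\label{e.rec}
M(\ell,p)\le C_3+C_3\ell^{-a}M(\ell,2p)^2 .
\end{equation}
Put $\Lambda=2^{2/s}$ and $M_*(\ell)=M(\ell,\lfloor\ell^{s/2}\rfloor)$.

First let $L/\Lambda\le\ell\le L$, and decompose $\int fh$ with the kernels $\psi_{z,r}$. The scales $r\le1$ contribute at most $C$. By the Cauchy--Schwarz inequality, the others contribute at most $\cE^{1/2}(\iint\g_L(x-y)f(x)f(y))^{1/2}\le C\cE^{1/2}L^{-s/2}$. So \eqref{e.energy} gives $M(\ell,2p)\le CL^{a/2}$, and \eqref{e.rec} gives $M_*(\ell)\le C_4$. We may take $C_4\ge2C_3$.

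For $\ell_0\le\ell\le L/\Lambda$, we have $M(\ell,2p)\le\Lambda^dM_*(\Lambda\ell)$ by the definition of $M$. Choose $\ell_1\ge\ell_0$ with $\ell_1^{-a}\Lambda^{2d}C_4^2\le1$ and $\ell_1^{s/2}\ge4$. Downward induction in \eqref{e.rec} gives $M_*(\ell)\le C_4$ for $\ell_1\le\ell\le L$. For $1\le\ell\le\ell_1$, use $M(\ell,p)\le\ell_1^dM(\ell_1,p)$. For $\ell\ge L$, covering $B_\ell$ by balls of radius $L$ gives $M(\ell,4)\le CM(L,4)$. This proves the bounds on $M$.

By \eqref{e.semi}, $\|\nu(\psi_{0,r})\|_4\le Cr^s$ for $r\ge1$, which bounds $\E X(B_1)^4$. Finally, $\sigma_N(B_{1/r})\le Cr^{-2d}\E\nu(\psi_{0,r})^2$ for every $r>0$. For $r\ge1$ this gives the first bound in \eqref{e.spec0}. For $r\le1$ it gives the second, by \eqref{e.small}.
\end{proof}

\section{Proof of Theorem~\ref{t.lower}}

We first bound the structure factor from below at most small wave vectors.

\begin{lemma}\label{l.mermin}
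Let $0<\kappa\le1/2$ and let $N$ be large. Then $S_N(k)\ge c\kappa^a$ for all but at most $CN\kappa^{d+2a}$ of the wave vectors with $\kappa\le|k|<2\kappa$.
\end{lemma}

\begin{proof}
Let $\partial$ denote the derivative in the direction $k/|k|$, and let $\partial_j$ be this derivative in $x_j$. Put $Y=\sum_je^{ik\cdot x_j}$ and $Y'=\sum_je^{ik\cdot x_j}(\beta\partial_jH-i|k|)$. Integration by parts and the identity $\sum_j\partial_jH=0$ give $|\E\bar YY'|=N|k|$ and $\E|Y'|^2=N(|k|^2+\beta I(k))$, where
\[
I(k)=\frac1N\E\sum_{j\ne l}\big(1-\cos k\cdot(x_j-x_l)\big)\,\partial^2\g_L(x_j-x_l).
\]
The Cauchy--Schwarz inequality yields Mermin's bound $S_N(k)\ge|k|^2/(|k|^2+\beta I(k))$.

Since $|\nabla^2\g_0(x)|\le C|x|^{-s-2}$, the contribution of $\g_0$ to $I(k)$ is at most $C|k|^2$, by \eqref{e.pairs} and \eqref{e.energy}. Let $G(q)=(q\cdot k/|k|)^2\hat\g_1(q)$, with $G(0)=0$. In Fourier variables, the contribution of $\g_1$ is
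\[
G(k)+\frac12\int\big(G(q+k)+G(q-k)-2G(q)\big)\sigma_N(dq).
\]
For $|q|\ge2|k|$, the second difference is at most $C|k|^2|q|^{-a}(1+|q|)^{-d-1}$. By \eqref{e.spec0}, its integral is at most $C|k|^2$. As $\sigma_N$ is even, we get
\[
I(k)\le C\kappa^{2-a}+CJ(k),\qquad J(k)=\int_{B_{4\kappa}\setminus\{k\}}|q-k|^{2-a}\sigma_N(dq).
\]
Because $a-2<d$, the sum of $J(k)$ over the annulus is at most $CN\kappa^{d+2-a}\sigma_N(B_{4\kappa})\le CN\kappa^{d+2+a}$. Hence $J(k)\le\kappa^{2-a}$ with at most $CN\kappa^{d+2a}$ exceptions, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
Let $f$ be $\one_{B_R}$ or $\varphi(\cdot/R)$, and let $\mathcal A_\kappa=B_{2\kappa}\setminus B_\kappa$. By Lemma~\ref{l.mermin} and the convergence of Riemann sums,
\[
\liminf_{N\to\infty}\int_{\mathcal A_\kappa}|\hat f|^2d\sigma_N\ge c\kappa^a\Big(\int_{\mathcal A_\kappa}|\hat f|^2dk-C\kappa^{d+2a}\sup_{\mathcal A_\kappa}|\hat f|^2\Big).
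\]

For the ball and $\kappa\ge C/R$, the asymptotics of Bessel functions show that the integral on the right is at least $cR^{d-1}/\kappa$, and that the supremum is at most $CR^{d-1}\kappa^{-d-1}$. So there is a constant $\kappa_0>0$ such that each dyadic $\kappa\in[C/R,\kappa_0]$ contributes at least $cR^{d-1}\kappa^{a-1}$. Summing gives the three cases of the theorem.

For $f=\varphi(\cdot/R)$, take $\kappa=1/R$. The analytic function $\hat\varphi$ does not vanish identically on $\mathcal A_1$, so the right side is at least $c_\varphi R^{d-a}=c_\varphi R^s$ for large $R$.

By the fourth moment bound in Proposition~\ref{p.apriori}, these lower bounds pass to every infinite volume limit.
\end{proof}

\begin{thebibliography}{BBNY19}

\bibitem[AS21]{AS} S.~Armstrong and S.~Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021).

\bibitem[BBNY19]{BBNY} R.~Bauerschmidt, P.~Bourgade, M.~Nikula and H.-T.~Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019).

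\bibitem[Ba78]{Baus} M.~Baus, Absence of screening in the two-dimensional electron liquid, \emph{J. Stat. Phys.} 19 (1978).

\bibitem[Bo21]{Bou} J.~Boursier, Optimal local laws and CLT for the circular Riesz gas, arXiv:2112.05881.

\bibitem[BL26]{BL} J.~Boursier and T.~Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem[CH25]{CH} A.~Cohen and F.~Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, arXiv:2510.27129.

\bibitem[DV23]{DV} D.~Dereudre and T.~Vasseur, Number-rigidity and $\beta$-circular Riesz gas, \emph{Ann. Probab.} 51 (2023).

\bibitem[FL86]{FL} C.~Fefferman and R.~de la Llave, Relativistic stability of matter I, \emph{Rev. Mat. Iberoamericana} 2 (1986).

\bibitem[LR26]{LR} R.~Lachi\`eze-Rey, From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes, arXiv:2606.22940.

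\bibitem[Leb21]{Leb} T.~Lebl\'e, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.

\bibitem[LS18]{LS} T.~Lebl\'e and S.~Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem[Lew22]{Lew} M.~Lewin, Coulomb and Riesz gases: the known and the unknown, \emph{J. Math. Phys.} 63 (2022).

\bibitem[Ma95]{Mat} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[Me68]{Mer} N.~D.~Mermin, Crystalline order in two dimensions, \emph{Phys. Rev.} 176 (1968).

\bibitem[PS25]{PS} L.~Peilen and S.~Serfaty, Local laws and fluctuations for super-Coulombic Riesz gases, with an appendix by X.~Ros-Oton, arXiv:2511.18623.

\bibitem[S23]{Ser} S.~Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

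\bibitem[Th23]{T2} E.~Thoma, Non-rigidity properties of the Coulomb gas, arXiv preprint, March 2023.

\bibitem[Th24]{T1} E.~Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem[To18]{Tor} S.~Torquato, Hyperuniform states of matter, \emph{Phys. Rep.} 745 (2018).

\end{thebibliography}
\end{document}
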